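\documentclass[a4paper,fleqn,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Unique factorisation of multipartite entanglement\\ under reversible asymptotic transformations}
\author{Claude}
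\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all reversible asymptotic LOCC transformations of multipartite pure states without perfect correlations. For three parties this condition says that no observable of one party can be predicted with certainty by a single other party. It holds on an open dense set, includes the $W$ states, and is stable under tensor products. We prove that a collection of such states is reversibly convertible into an arbitrary second collection, of any dimensions, if and only if the two have the same prime tensor factors with the same multiplicities. If the factors differ but the marginal entropies agree, the fidelity of every protocol decays exponentially.
\end{abstract}

\section{Introduction}

We study when many copies of one multipartite pure state can be turned into copies of another one and back without loss, by local operations and classical communication (LOCC).

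For two parties this is always possible, at the rate given by the ratio of the entanglement entropies \cite{BBPS}. The concentration can be carried out by measuring the isotypic component of the tensor power \cite{MH}, whose distribution obeys the large deviation principle of Keyl and Werner \cite{KW}. Botero, Christandl and Vrana \cite{BCV} extended this principle to the moment map of any compact connected group. For a product of unitary groups the moment map is the tuple of marginals, and their motivations included multipartite entanglement measures \cite{Vrana} and the concentration of $W$ states \cite{BM}. The limiting value of their estimator accounts for the marginal entropies. Behind these applications lies the question of what \emph{else} is conserved when there are three or more parties.

This question goes back to Bennett, Popescu, Rohrlich, Smolin and Thapliyal \cite{BPRST}. They showed that single copies are interconvertible only when they are equivalent under local unitaries (LU), and asked for a minimal set of states that generates all others reversibly in the limit of many copies. We show that, in the absence of perfect correlations, passing to this limit creates no equivalences beyond the regrouping of tensor factors.

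Let there be $k\ge3$ parties. States are pure, and the Hilbert space of a party is always the support of its marginal. An entangled state is \emph{prime} if it is not LU-equivalent to a tensor product of two entangled $k$-party states. By induction on the dimension, every entangled state is a tensor product of primes.

For each party $A$ fix a partition of the other parties into two nonempty groups $B$ and $C$ (for $k=3$ there is no choice). We say that $A$ is \emph{perfectly correlated} with $B$ in $\psi$ if $P\psi=Q\psi$ for some projections $P\neq0,1$ on $A$ and $Q$ on $B$. A state is \emph{diffuse} if no party is perfectly correlated with either of its two groups. This property passes to tensor products and to tensor factors. It holds for the $W$, Dicke and totally antisymmetric states, and on an open dense set of states in $(\mathbb{C}^d)^{\otimes k}$ (Example~\ref{ex:diffuse}).

A \emph{combination} is a finite formal sum $x=\sum_ir_i\psi_i$ of states with coefficients $r_i>0$. We put $x^{(n)}=\bigotimes_i\psi_i^{\otimes\lfloor r_in\rfloor}$ and $S_A(x)=\sum_ir_iS_A(\psi_i)$, where $S_A$ is the entropy of the marginal on $A$. We say that $x$ is \emph{convertible} to $y$ if LOCC channels map $x^{(n)}\otimes\chi_n$ to $y^{(n)}$ with fidelity tending to $1$, for some auxiliary states $\chi_n$ of dimension $e^{o(n)}$. This allows a sublinear amount of quantum communication and a sublinear number of extra copies.

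\begin{theorem}[Unique factorisation]\label{thm:main}
Let $x=\sum_ir_i\psi_i$ be a combination of pairwise LU-inequivalent diffuse primes, and let $y=\sum_js_j\varphi_j$ be a combination of arbitrary pairwise LU-inequivalent primes. Then $x$ and $y$ are convertible to each other if and only if they coincide, that is, after reordering, $\varphi_i$ is LU-equivalent to $\psi_i$ and $s_i=r_i$ for every $i$.
\end{theorem}

\begin{theorem}[Exponential decay]\label{thm:decay}
Let $x$ and $y$ be as above and suppose that they do not coincide. If $S_A(x)\le S_A(y)$ for every party $A$, then there is a $c>0$ with the following property. For all large $n$, every separable channel applied to $x^{(n)}$ and an auxiliary state of dimension at most $e^{cn}$ has fidelity at most $e^{-cn}$ with $y^{(n)}$. The same holds with $x$ and $y$ exchanged.
\end{theorem}

Nothing is assumed about $y$, so Theorem~\ref{thm:main} describes the entire equivalence class of $x$. Applied to two factorisations of one state, it shows that the prime factors of a diffuse state are unique. The following consequences are immediate.

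\begin{corollary}\leavevmode
\begin{enumerate}[(i)]
\item An entangled diffuse state and an arbitrary state are reversibly interconvertible at some rate if and only if both are LU-equivalent to tensor powers of a common state. In particular, a $W$ state can be reversibly converted only into its own tensor powers.
\item A set of states that reversibly generates all $k$-party states must contain a tensor power of every diffuse prime, up to LU-equivalence.
\item If a diffuse prime $\psi$ is not LU-equivalent to its complex conjugate $\bar\psi$, then the fidelity of converting $\psi^{\otimes n}$ to $\bar\psi^{\otimes n}$ decays exponentially.
\end{enumerate}
\end{corollary}

Some hypothesis is needed, since bipartite states and states of the form $\sum_i\sqrt{p_i}\ket{i\cdots i}$ are classified by their entropy \cite{BPRST}. We do not classify the combinations that contain perfect correlations. Our proof shows only that none of them is equivalent to a diffuse one.

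The main difficulty is that a protocol may act on all copies jointly, while the sublinear communication can hide the behaviour of every individual copy. We first extract from the protocol a product of local contractions giving a subexponential overlap between $x^{(n)}$ and $y^{(n)}$. Repeated canonical purification then produces two weakly correlated replicas of one party, and convexity shows that their modular Hamiltonians for $x$ and for $y$ agree up to fluctuations of size $o(\sqrt n)$. The key step is to tilt the contraction by elements of the complexified group. The tilting idea is taken from \cite{BCV}, but here a different random element acts on each copy. This decouples the replicas and yields a linear relation between the single-copy observables of $x$ and of $y$. Since bounded observables are never Gaussian, the relation has to be a permutation of tensor factors.

Section~\ref{sec:prelim} collects facts on transfer operators, canonical purifications and nearly product states. Section~\ref{sec:proof} contains the proofs. We reduce to overlaps in Section~\ref{sec:overlap} and construct the replicas in Section~\ref{sec:chains}. The linear relation is derived in Sections~\ref{sec:tilting} and~\ref{sec:modular}, and shown to be a permutation in Section~\ref{sec:matching}. Sections~\ref{sec:local} and~\ref{sec:end} complete the argument.

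\paragraph{Related work.}
Linden, Popescu, Schumacher and Westmoreland \cite{LPSW} showed that the regularised relative entropy of entanglement of two-party marginals is conserved in reversible transformations. Ac\'in, Vidal and Cirac \cite{AVC} used this to show that EPR and GHZ states do not generate all tripartite states, and Groisman, Linden and Popescu \cite{GLP} gave evidence against finite generating sets. For single copies, Kraus \cite{Kraus} exhibited states incomparable with their conjugates, Sauerwein, Wallach, Gour and Kraus \cite{SWGK} proved that generic states are isolated, and de Vicente \cite{deV} studied interconvertibility without LU-equivalence. Our reflections are the canonical purifications of Dutta and Faulkner \cite{DF}. Removing correlations by a random tilt is familiar from stochastic localisation \cite{Eldan}. Section~\ref{sec:modular} is a variant of the equality analysis of Petz \cite{Petz}, and Section~\ref{sec:matching} is a noncommutative form of the Darmois--Skitovich argument, as used in independent component analysis \cite{Comon}.

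\section{Preliminaries}\label{sec:prelim}

Hilbert spaces are finite dimensional and $\norm[p]{\cdot}$ is the Schatten norm. We write $\tau(X)=\Tr\tau X$ for a density operator $\tau$. Asymptotic statements refer to an infinite set of $n$, which may be thinned as we go. The tensor factors of a pure state are called its \emph{legs}.

Two combinations $x,y$ with the same legs are \emph{in contact} if there are contractions $M_\nu$, one for each leg $\nu$ and depending on $n$, such that
\begin{equation}\label{eq:contact}
\Big|\Big\langle y^{(n)},\Big(\bigotimes_\nu M_\nu\Big)x^{(n)}\Big\rangle\Big|\ge e^{-o(n)}.
\end{equation}

\begin{lemma}\label{lem:entropy}
If $x$ and $y$ are in contact, then $S_L(x)=S_L(y)$ for every set $L$ of legs.
\end{lemma}
\begin{proof}
View the two vectors as operators across the cut $L|L^c$. By H\"older's inequality the overlap is at most $\|x^{(n)}\|_{2/(1+\theta)}\|y^{(n)}\|_{2/(1-\theta)}$. Taking logarithms and dividing by $n$ gives $0\le\frac\theta2(S_L(x)-S_L(y))+O(\theta^2)$ for small $\theta$ of either sign.
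\end{proof}

\subsection{Transfer operators}

Let $\tau$ be a faithful density operator on $H$. We equip $\mathcal{B}(H)$ with the inner product $\ip{X}{Y}_\tau=\Tr\tau^{1/2}X^*\tau^{1/2}Y$. Let $V$ be the real subspace of Hermitian $X$ with $\tau(X)=0$. The map $DX=\tau X\tau^{-1}$ is a positive operator for this inner product. A subspace is \emph{invariant} if it is preserved by all $D^{it}$, $t\in\mathbb{R}$.

We use the following standard facts \cite{Takesaki,Lindblad}. If $\cA$ is an invariant unital $*$-subalgebra, then $\tau=\tau_1\tau_2$ with positive $\tau_1\in\cA$ and $\tau_2\in\cA'$. Hence $\cA'$ is invariant too, and if $\cA\ne\mathbb{C}1$ then $\cA$ contains a projection $P\ne0,1$ commuting with $\tau$. The fixed points of a unital completely positive map preserving $\tau$ form an invariant $*$-subalgebra.

Let $A$ and $B$ be disjoint sets of legs of $\psi$, and let $\tau$ be the marginal on $A$. The \emph{transfer operator} $K=K_{AB}$ is
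\begin{equation}
KY=\tau^{-1/2}\Tr_B\big(\rho_{AB}(1\otimes Y)\big)\tau^{-1/2},
\end{equation}
so that $\ip{X}{KY}_\tau=\ip{\psi}{(X\otimes Y)\psi}$ for Hermitian $X$. Its adjoint is $K_{BA}$. Both are unital, and become completely positive after a transposition. Thus $\Gamma=K_{AB}K_{BA}$ is a unital completely positive map preserving $\tau$, with eigenvalues in $[0,1]$.

\begin{lemma}\label{lem:perfect}
The following are equivalent:
\begin{enumerate}[(i)]
\item $\Gamma$ has the eigenvalue $1$ on $V$;
\item $A$ is perfectly correlated with $B$;
\item some projection $P\ne0,1$ on $A$ commutes with the marginal on the complement of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (i) and choose a fixed projection $P\ne0,1$ of $\Gamma$ commuting with $\tau$. Put $Q=K_{BA}P$, so that $0\le Q\le1$ and $K_{AB}Q=P$. The positive operators $(1-P)\otimes Q$ and $P\otimes(1-Q)$ both have expectation $\ip{1-P}{P}_\tau=0$. Hence $P\psi=Q\psi$, and tracing out $B$ gives (iii).

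Given (iii), a Schmidt decomposition adapted to $P$ gives (ii). Given (ii), tracing out shows that $P$ and $Q$ commute with the respective marginals. Then $\ip{P}{KQ}_\tau$ equals the squared norms of both $P$ and $Q$. Since $\norm{K}\le1$, we get $\Gamma P=P$, which gives (i).
\end{proof}

Condition (i) shows that a tensor product is diffuse if and only if its factors are.

\begin{example}\label{ex:diffuse}
By (iii), a state is diffuse whenever, for any two parties $A,A'$, only scalars on $A$ commute with $\rho_{AA'}$. For $W$ and Dicke states, a partial matrix element of $\rho_{AA'}$ is a nonzero multiple of $|1\rangle\langle0|$, so the condition holds. For the totally antisymmetric state it holds because $\rho_{AA'}$ is proportional to $1$ minus the swap.

In $(\mathbb{C}^d)^{\otimes k}$ take the uniform superposition of the basis vectors in which two parties hold the same nonzero symbol and the others hold $0$. The partial matrix elements include nonzero multiples of $|a\rangle\langle0|$ for all $a\neq0$, so the condition holds here too. It is Zariski open, and therefore holds on an open dense set of full measure.
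\end{example}

\subsection{Reflections}

The \emph{reflection} of $\psi$ along a set $L$ of legs is $\rho_{L^c}^{1/2}$, viewed as a unit vector in $H_{L^c}\otimes\overline{H_{L^c}}$. Its legs are those of $L^c$ and their mirror images. Reflections commute with tensor products.

Let $\rho$ and $\sigma$ be the marginals of $\Psi$ and $\Phi$ on $L^c$, and let $M$ and $M_L$ be contractions on $L^c$ and $L$. As in \cite{ANSV}, H\"older's inequality gives
\begin{equation}\label{eq:reflect}
|\ip{\Phi}{(M\otimes M_L)\Psi}|^2\le\|\sigma^{1/2}M\rho^{1/2}\|_1^2\le\|\sigma^{1/4}M\rho^{1/4}\|_2^2=\Tr M^*\sigma^{1/2}M\rho^{1/2}.
\end{equation}
The right hand side is the overlap of the two reflections under $M\otimes\overline M$. So reflection preserves contact, with the same contractions on the remaining legs and their conjugates on the mirror images.

In a Schmidt basis $K_{LL^c}$ is the transposition. Therefore, for Hermitian $X,Y$ on $L^c$, the expectation of $X\otimes\overline Y$ in the reflection is
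\begin{equation}\label{eq:twopoint}
\Tr\rho^{1/2}X\rho^{1/2}Y=\ip{K_{LL^c}X}{K_{LL^c}Y}.
\end{equation}

\subsection{Nearly product states}

Consider $O(n)$ sites $(H_j,\tau_j)$ taken from a finite list, and put $\tau=\bigotimes_j\tau_j$. Let $\fm$ be the complexification of $\bigoplus_jV_j$. We identify an element of $\fm$ with the sum of its components, which is an operator on $\bigotimes_jH_j$.

\begin{lemma}\label{lem:product}
Let $\omega\le e^{\epsilon n}\tau$ be a density operator, with $\epsilon\le1$.
\begin{enumerate}[(i)]
\item The site marginals satisfy $\sum_j\norm[1]{\omega_j-\tau_j}\le C\epsilon^{1/2}n$. The forms $\omega(X^*Y)$ and $\tau(X^*Y)$ on $\fm$ differ by at most $C\epsilon^{1/4}n$ in trace norm.
\item Let $Z_{a,l}\in\fm$ be Hermitian, where $a$ takes $O(n)$ values and $1\le l\le r$. Suppose that $\|\sum_ac_aZ_{a,l}\|_\tau\le R\norm[2]{c}$ for all $c$ and $l$, and put $W_a=e^{iZ_{a,1}}\cdots e^{iZ_{a,r}}$. Then $\sum_a|\omega(W_a)-\tau(W_a)|\le C_{r,R}\,\epsilon^{1/4}n$.
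\end{enumerate}
\end{lemma}
\begin{proof}
Fix an informationally complete measurement on each type of site. Fix also a linear unbiased estimator $X\mapsto\hat X(y)$, which is real for Hermitian $X$ and has $\hat1=1$. The product of the estimators is unbiased for a product operator.

Let $y$ and $y'$ be the strings of outcomes under $\omega$ and $\tau$. The second has a product distribution, and the relative entropy is at most $\epsilon n$. By Marton's inequality \cite{Marton} they can be coupled so that the number $N$ of differing sites has $\mathbb{E}N\le C\epsilon^{1/2}n$. This gives the bound on the marginals.

Let $v(y)$ be the vector of estimators of an orthonormal basis of $\bigoplus_jV_j$. Then $\norm{v}^2\le Cn$ and $\norm{v(y)-v(y')}^2\le CN$. Hence the matrices $\mathbb{E}\,vv^T$ for $y$ and $y'$ differ by at most $C\epsilon^{1/4}n$ in trace norm. They agree with the two forms except in the diagonal blocks, which are controlled by the marginals. This proves (i).

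For (ii), let $b_{aj}^2$ be the sum over $l$ of the squared norms of the $j$th component of $Z_{a,l}$. The sums $\sum_jb_{aj}^2$ and $\sum_ab_{aj}^2$ are bounded. The operator $W_a$ is a product over the sites. With $Z_a=\sum_lZ_{a,l}$, its estimator is
\begin{equation}
\hat W_a(y)=e^{i\hat Z_a(y)}\prod_j\big(1+r_{aj}(y_j)\big),\qquad|r_{aj}|\le Cb_{aj}^2.
\end{equation}
Thus $|\hat W_a(y)-\hat W_a(y')|\le C|\hat Z_a(y)-\hat Z_a(y')|+C\sum_{j:y_j\ne y_j'}b_{aj}^2$. The hypothesis gives $\sum_a|\hat Z_a(y)-\hat Z_a(y')|^2\le CN$. So the sum over $a$ is at most $C\sqrt{nN}+CN$, and we take the expectation.
\end{proof}

\section{Reversible transformations}\label{sec:proof}

Throughout, $\Psi=x^{(n)}$ and $\Phi=y^{(n)}$. Each individual copy of a $\psi_i$ or $\varphi_j$ is called a \emph{site}. Primed symbols refer to $\Phi$.

\subsection{From protocols to overlaps}\label{sec:overlap}

\begin{proposition}\label{prop:overlap}
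Suppose that $S_A(x)\le S_A(y)$ for every party $A$, and that separable channels map $\Psi\otimes\chi_n$ to $\Phi$ with fidelity $F\ge e^{-o(n)}$, where $\chi_n$ has dimension $e^{o(n)}$. Then $x$ and $y$ are in contact.
\end{proposition}
\begin{proof}
Put $\Psi_1=\Psi\otimes\chi_n$ and fix $\delta>0$. By Cram\'er's theorem there are projections $P_A$ on the input and $Q_A$ on the output of each party, which change $\Psi_1$ and $\Phi$ by exponentially small amounts, such that
\begin{equation}
\Tr P_A\le e^{n(S_A(x)+\delta)},\qquad Q_A\tau_A'Q_A\le e^{-n(S_A(y)-\delta)}.
\end{equation}
Here $\tau'_A$ is the marginal of $\Phi$. Let $P=\bigotimes_AP_A$, and let $M_z$ be product Kraus operators of the channel. For large $n$,
\begin{equation}
\sum_z|\ip{\Phi}{M_zP\Psi_1}|^2\ge\frac F2,\qquad\sum_z\Big(\norm{M_zP\Psi_1}^2+\frac{\norm[2]{M_zP}^2}{\Tr P}\Big)\le2.
\end{equation}
Choose a term with $M_zP\neq0$ for which the ratio of the summands is at least $F/4$. Rescale $M_zP$ to $M=\bigotimes_AM_A$ with $\norm[2]{M_A}^2=\Tr P_A$. Then
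\begin{equation}\label{eq:branch}
|\ip{\Phi}{M\Psi_1}|\ge\tfrac12\sqrt F\max\{1,\norm{M\Psi_1}\}.
\end{equation}

Let $\Pi_A$ be the spectral projection of $M_AM_A^*$ for the eigenvalues above $e^{4\delta n}$. Its rank is at most $e^{n(S_A(x)-3\delta)}$, so $\norm{\Pi_AQ_A\Phi}^2\le e^{-2\delta n}$. Hence $\bigotimes_A(1-\Pi_A)\Phi$ is exponentially close to $\Phi$. By \eqref{eq:branch}, substituting it for $\Phi$ decreases the overlap at most by a factor of $2$.

The contractions $e^{-2\delta n}(1-\Pi_A)M_A$ therefore give an overlap of at least $\frac14\sqrt Fe^{-2k\delta n}$ between $\Psi_1$ and $\Phi$. Expanding $\chi_n$ in a product basis removes it at the cost of a factor $e^{o(n)}$. Now let $\delta\to0$ slowly.
\end{proof}

From now on we assume that $x$ and $y$ are in contact and that the $\psi_i$ are diffuse. We will show that $x$ and $y$ coincide.

\subsection{Chains and atoms}\label{sec:chains}

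Fix a party $A$ with its groups $B$ and $C$, and let $\psi$ be any of the states in $x$ or $y$. Reflect $\psi$ along $B$, then along the mirror image of $A$, then along the new mirror image of $A$, and so on. For $m=2^j$ let $\rho^{(m)}$ be the marginal on $A$ and its mirror image after $j+1$ reflections.

Let $f_a$ be an orthonormal eigenbasis of $\Gamma=K_{AB}K_{BA}$ on $V$, with eigenvalues $\lambda_a$, and put $\tilde\tau=\tau\otimes\bar\tau$. By \eqref{eq:twopoint} and induction on $j$,
\begin{equation}\label{eq:chain}
\rho^{(m)}=\tilde\tau^{1/2}\Big(1+\sum_a\lambda_a^m\,f_a\otimes\overline{f_a}\Big)\tilde\tau^{1/2}.
\end{equation}

\begin{lemma}\label{lem:ydiffuse}
Every $\varphi_j$ is diffuse.
\end{lemma}
\begin{proof}
By \eqref{eq:reflect} and Lemma~\ref{lem:entropy}, the weighted sum of the mutual informations of the states $\rho^{(m)}$ is the same for $x$ and $y$. For $x$ it tends to $0$ as $m\to\infty$, by Lemma~\ref{lem:perfect}. So $\rho^{(m)}$ tends to a product state for every $\varphi_j$, and all its $\lambda_a$ are less than $1$. The same argument applies to $C$ and to every party.
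\end{proof}

For all our states $\rho^{(m)}$ is thus invertible when $m$ is large. A singular value decomposition gives
\begin{equation}\label{eq:log}
\ln\rho^{(m)}=h\otimes1+1\otimes\tilde h+\sum_\alpha c_\alpha\,X_\alpha\otimes\overline{\tilde X_\alpha},\qquad c_\alpha>0,
\end{equation}
where $(X_\alpha)$ and $(\tilde X_\alpha)$ are orthonormal families in $V$. Let $\ell^{(m)}$ be the span of the $X_\alpha$. We restrict $m$ to a subsequence along which, for each of our finitely many states, $\ell^{(m)}$ has constant dimension and converges to a subspace $\ell\subseteq V$. Let $\hat\ell$ be the smallest invariant subspace containing $\ell$.

\begin{lemma}\label{lem:generate}
The space $\hat\ell$ generates $\mathcal{B}(H_A)$ as a unital algebra.
\end{lemma}
\begin{proof}
Let $\cA$ be the generated algebra, which is invariant. Let $Q$ be the orthogonal projection onto $\cA^\perp$, which commutes with $D$. Suppose that some $f_a$ with $\lambda_a>0$ is not in $\cA$. Let $\mu$ be the largest such eigenvalue, and put $g=\sum_{\lambda_a=\mu}f_a\otimes\overline{f_a}$.

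The terms of \eqref{eq:chain} with $\lambda_a>\mu$ lie in $\cA\otimes\overline\cA$. Since $\tau=\tau_1\tau_2$ with $\tau_1\in\cA$ and $\tau_2\in\cA'$, we obtain
\begin{equation}
\ln\rho^{(m)}-\ln\tilde\tau\in\cA\otimes\overline\cA+\mu^m\big(\mathcal{D}g+o(1)\big).
\end{equation}
Here $\mathcal{D}$ is the derivative of $c\mapsto\ln\big(\tilde\tau^{1/2}(1+c)\tilde\tau^{1/2}\big)$ at $0$. In an eigenbasis of $\tilde\tau$ it multiplies the entry belonging to the eigenvalues $p,q$ by $\sqrt{pq}\,(\ln p-\ln q)/(p-q)$, read as $1$ if $p=q$. This is a positive function of $p/q$, so $\mathcal{D}$ is invertible and commutes with $Q\otimes\overline Q$.

Pair the second factor with $\overline Y$ for any $Y\in V\cap\cA^\perp$, and divide by $\mu^m$. Up to scalars, the result lies in $\ell^{(m)}$ and converges to the corresponding pairing of $\mathcal{D}g$. That pairing therefore lies in $\ell+\mathbb{C}1\subseteq\cA$. Hence $(Q\otimes\overline Q)\mathcal{D}g=0$, and so $\sum_{\lambda_a=\mu}Qf_a\otimes\overline{Qf_a}=0$. This forces $Qf_a=0$ for these $a$, a contradiction.

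Thus $\ran K_{AB}=\ran\Gamma\subseteq\cA$. If $\cA\ne\mathcal{B}(H_A)$, then $\cA'$ contains a projection $P\neq0,1$ commuting with $\tau$. It commutes with every $\tau^{1/2}(K_{AB}Y)\tau^{1/2}$, hence with $\rho_{AB}$. By Lemma~\ref{lem:perfect}, $A$ is then perfectly correlated with $C$, which is excluded.
\end{proof}

Call two subspaces of $V$ \emph{independent} if they commute and $\tau(XY)=\tau(X)\tau(Y)$ for $X$ and $Y$ in the algebras they generate. Split $\hat\ell$ into independent direct summands for as long as possible. By Lemma~\ref{lem:generate} the algebras of the summands are factors, so we arrive at
\begin{equation}
H_A=\bigotimes_aH_a,\qquad\tau=\bigotimes_a\tau_a,\qquad\hat\ell=\bigoplus_a\ell_a.
\end{equation}
Each $\ell_a\neq0$ is invariant, generates $\mathcal{B}(H_a)$, and cannot be split further. We call the $H_a$ \emph{atoms}.

Let $\cH$ and $\cH'$ be the spaces of party $A$ in $\Psi$ and $\Phi$. From here on $\tau$ and $\tau'$ denote the marginals on these spaces, which are products over the sites and also over the atoms. A contraction $\cH\to\cH'$ is \emph{local} if it has the form
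\begin{equation}
\Big(\bigotimes_au_a\Big)\otimes M_0,
\end{equation}
where each $u_a$ is a unitary from an atom of $\cH$ to an atom of $\cH'$, and the contraction $M_0$ acts between the remaining atoms, of which there are $o(n)$ on each side.

\begin{proposition}\label{prop:local}
In \eqref{eq:contact}, the contraction of party $A$ can be replaced by a local one, leaving the contractions of the other parties unchanged.
\end{proposition}

The proof occupies the next four sections. We may assume $S_A(x)=S_A(y)>0$, since otherwise $\cH$ and $\cH'$ are one dimensional.

\subsection{Tilting}\label{sec:tilting}

For operators $\cH\to\cH'$ put $\ip{N}{M}_*=\Tr\tau^{1/2}N^*\tau'^{1/2}M$. By the Schmidt decompositions of $\Psi$ and $\Phi$, the overlap \eqref{eq:contact}, as a function of $M_A$, is $\ip{N}{M_A}_*$ for a contraction $N$. Since $\norm[*]{M_A}\le1$, we have $\norm[*]{N}\ge e^{-o(n)}$.

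The operators $\tau$ and $\tau'$ have polynomially many eigenvalues. So there are eigenprojections $R,R'$, with eigenvalues $t,t'$, such that $G=R'NR$ satisfies
\begin{equation}
\ip{N}{G}_*=\norm[*]{G}^2\ge e^{-o(n)}.
\end{equation}
In particular \eqref{eq:contact} holds with $M_A=G$. Moreover $\norm[*]{G}^2\le\sqrt{tt'}\min\{1/t,1/t'\}$, so $t/t'=e^{\pm o(n)}$. The operator $\xi_0=\tau'^{1/4}G\tau^{1/4}$ therefore satisfies
\begin{equation}\label{eq:xi0}
e^{-o(n)}\le\norm[2]{\xi_0}\le1,\qquad\xi_0^*\xi_0\le e^{o(n)}\tau,\qquad\xi_0\xi_0^*\le e^{o(n)}\tau'.
\end{equation}

Let $\fm$ and $\fm'$ be the spaces of Lemma~\ref{lem:product} for the sites of $\cH$ and $\cH'$. Let $\fl^{(m)},\fl,\hat\fl\subseteq\fm$ be the complexified direct sums of the spaces $\ell^{(m)},\ell,\hat\ell$ over the sites, and similarly in $\fm'$. Given $\xi:\cH\to\cH'$, define two maps into the Hilbert--Schmidt space of such operators by
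\begin{equation}
\Lambda X=\xi\,(D^{-1/4}X)\quad(X\in\fm),\qquad\Lambda'Y=(D'^{1/4}Y)\,\xi\quad(Y\in\fm').
\end{equation}
They would be isometries if $\xi^*\xi=\tau$ and $\xi\xi^*=\tau'$.

\begin{lemma}\label{lem:tilt}
There are products over the sites, $E=\bigotimes_i(1+e_i)$ and $E'=\bigotimes_j(1+e'_j)$, with $\norm{e_i},\|e'_j\|\to0$ uniformly, such that $\xi=E'\xi_0E/\norm[2]{E'\xi_0E}$ has the following properties.
\begin{enumerate}[(i)]
\item $\xi^*\xi\le e^{o(n)}\tau$ and $\xi\xi^*\le e^{o(n)}\tau'$.
\item There are isometries $U,U'$ with $\norm[2]{\Lambda-U}^2+\norm[2]{\Lambda'-U'}^2=o(n)$.
\item The projections $\Pi$ and $\Pi'$ onto $U\fl$ and $U'\fl'$ satisfy $\norm[2]{\Pi-\Pi'}^2=o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first fix $m$. The letter $\eta$ stands for quantities with $\lim_m\limsup_n\eta=0$.

\emph{A variance bound.} Let $\rho$ and $\sigma$ be the products of the states $\rho^{(m)}$ over the sites of $\Psi$ and $\Phi$. Put $\mathbf{G}=G\otimes\overline G$ and
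\begin{equation}
\norm[(z)]{\mathbf{X}}^2=\Tr\mathbf{X}^*\sigma^{1/2-z}\mathbf{X}\rho^{1/2+z},\qquad f(z)=\ln\norm[(z)]{\mathbf{G}}^2.
\end{equation}
The function $f$ is convex, and $f\le0$ on $[-\frac12,\frac12]$ by H\"older's inequality. Apply \eqref{eq:reflect} to the reflections of Section~\ref{sec:chains}, and once more along all legs other than the two ends. This gives $f(0)\ge-o(n)$. By convexity $f'(\frac14)-f'(-\frac14)=o(n)$, so we can choose $z=z_n\to0$ with $f''(z)=o(n)$.

The map $\mathbf{X}\mapsto\mathbf{X}\ln\rho-(\ln\sigma)\mathbf{X}$ is self-adjoint and commutes with the weight defining the norm. Thus $f''(z)$ is its variance, that is,
\begin{equation}\label{eq:variance}
\norm[(z)]{\mathbf{Z}}^2\le o(n)\norm[(z)]{\mathbf{G}}^2,\qquad\mathbf{Z}=\mathbf{G}\ln\rho-(\ln\sigma)\mathbf{G}-f'(z)\mathbf{G}.
\end{equation}

\emph{Decoupling the replicas.} On a site $i$ write
\begin{equation}
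(\rho_i^{(m)})^{1/2+z}=\tau_i^{1/2}\otimes\bar\tau_i^{1/2}+\sum_\beta A_\beta\otimes B_\beta
\end{equation}
with boundedly many Hermitian $A_\beta,B_\beta$ of norm at most $\eta$. With independent uniform signs $\varepsilon_\beta$, this is the expectation of $p_i\otimes\tilde p_i$, where $p_i=\tau_i^{1/2}+\sum\varepsilon_\beta A_\beta$ and $\tilde p_i=\bar\tau_i^{1/2}+\sum\varepsilon_\beta B_\beta$. These are positive definite when $m$ is large.

Doing this independently on all sites gives $\rho^{1/2+z}=\mathbb{E}\,p\otimes\tilde p$, and likewise $\sigma^{1/2-z}=\mathbb{E}\,q\otimes\tilde q$. So both sides of \eqref{eq:variance} are expectations, and for some choice of the signs
\begin{equation}\label{eq:pinned}
\|(q\otimes\tilde q)^{1/2}\,\mathbf{Z}\,(p\otimes\tilde p)^{1/2}\|_2^2\le o(n)\,\|q^{1/2}Gp^{1/2}\|_2^2\,\|\tilde q^{1/2}\overline G\tilde p^{1/2}\|_2^2.
\end{equation}
Let $\xi$ and $\tilde\xi$ be the normalisations of the two operators on the right. Then $\xi$ has the required form, with $\norm{e_i},\|e_j'\|\le\eta$.

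By \eqref{eq:xi0}, $\xi^*\xi\le e^{\eta n}\tau$ and $\xi\xi^*\le e^{\eta n}\tau'$. Lemma~\ref{lem:product}(i) gives $\norm[1]{\Lambda^*\Lambda-1}\le\eta n$. The isometry $U$ in a polar decomposition of $\Lambda$ then satisfies $\norm[2]{\Lambda-U}^2\le\eta n$. The same statements hold for $\Lambda'$, and for $\tilde\xi$.

\emph{Comparing the ranges.} Put $\Lambda_1X=\xi\,p^{-1/2}Xp^{1/2}$ and $\Lambda'_1Y=q^{1/2}Yq^{-1/2}\xi$, and define $\tilde\Lambda_1$ in the same way from $\tilde\xi$ and $\tilde p$. Since $p_i$ is within $\eta$ of $\tau_i^{1/2}$, we have $\norm[2]{\Lambda_1-\Lambda}^2\le\eta n$, and similarly for $\Lambda_1'$. Let $\Pi'_1$ be the projection onto the span of $\xi$ and $\Lambda'_1\fl'^{(m)}$.

Insert \eqref{eq:log} into \eqref{eq:pinned}. Apply $1-\Pi_1'$ to the first replica, and the projection onto $\tilde\xi^\perp$ to the second. This removes every term that contains $\xi$ or $\tilde\xi$ as a tensor factor, and all remaining terms coming from $\ln\sigma$. What is left is
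\begin{equation}
\Big\|\sum_\alpha c_\alpha(1-\Pi'_1)\Lambda_1X_\alpha\otimes w_\alpha\Big\|^2=o(n).
\end{equation}
Here $\alpha$ runs over the terms of \eqref{eq:log} at all sites, and $w_\alpha$ is the component of $\tilde\Lambda_1\overline{\tilde X_\alpha}$ orthogonal to $\tilde\xi$.

By Lemma~\ref{lem:product}(i), the Gram matrix of the $w_\alpha$ is within $\eta n$ of the identity in trace norm. So all but $\eta n$ of its eigenvalues exceed $\frac12$. The $c_\alpha$ have a positive lower bound depending only on $m$. Hence $(1-\Pi'_1)\Lambda_1$ has squared Hilbert--Schmidt norm $o(n)$ on a subspace of $\fl^{(m)}$ of codimension at most $\eta n$. On the orthogonal complement of this subspace it has squared norm at most $\eta n$, because $\Lambda_1$ is close to an isometry.

As $\ell^{(m)}\to\ell$, we conclude that $\norm[2]{(1-\Pi_1')\Pi}^2\le\eta n$. We also have $\norm[2]{(1-\Pi'_1)\Pi'}^2\le\eta n$, and the rank of $\Pi_1'$ exceeds that of $\Pi'$ by at most one. So $\norm[2]{\Pi'_1-\Pi'}^2\le\eta n$, and therefore $\norm[2]{(1-\Pi')\Pi}^2\le\eta n$. By symmetry the same holds with $\Pi$ and $\Pi'$ exchanged. Letting $m\to\infty$ slowly with $n$ proves the lemma.
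\end{proof}

\subsection{Modular invariance}\label{sec:modular}

We now extend the relation between $\fl$ and $\fl'$ to their invariant hulls. An operator between $\fm$ and $\fm'$ is \emph{real} if it commutes with $J:X\mapsto X^*$.

\begin{lemma}\label{lem:O}
There are real contractions $O:\hat\fl\to\hat\fl'$ with $\norm[2]{O^*O-1}^2+\norm[2]{OO^*-1}^2=o(n)$ such that, summing over orthonormal bases of $\hat\fl$ and $\hat\fl'$,
\begin{equation}\label{eq:relation}
\sum_X\|\xi X-(D'^{1/2}OX)\xi\|_2^2+\sum_Y\|Y\xi-\xi(D^{-1/2}O^*Y)\|_2^2=o(n).
\end{equation}
\end{lemma}
\begin{proof}
Define $T:\fm\to\fm'$ by $\ip{Y}{TX}_{\tau'}=\Tr\xi^*Y^*\xi X$. It is real, and $\Lambda'^*\Lambda=D'^{1/4}TD^{-1/4}$. Write $T_w=D'^wTD^{-w}$. Since $JDJ=D^{-1}$, we have $JT_{1/4}J=T_{-1/4}$.

Call a sequence of operators on $\fm\oplus\fm'$ negligible if its trace norm is $o(n)$. The bounded sequences modulo the negligible bounded ones form a $C^*$-algebra, and we work in a faithful representation of it. By Lemma~\ref{lem:tilt}(ii), $T_{1/4}-U'^*U$ is negligible. So $T$ defines an element of this algebra, and $T_{\pm1/4}$ are contractions there.

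Let $P$ and $P'$ be the projections onto $\fl$ and $\fl'$. By Lemma~\ref{lem:tilt}(iii), $O_+=T_{1/4}P$ is a partial isometry from $P$ onto $P'$. So is its conjugate $O_-=T_{-1/4}P$. Since $T_{1/4}$ is a contraction, $T_{1/4}^*P'=O_+^*$. Thus
\begin{equation}
TD^{1/4}P=D'^{1/4}O_-,\qquad T^*D'^{1/4}P'=D^{1/4}O_+^*,
\end{equation}
and so $T^*TD^{1/4}P=D^{1/4}O_+^*O_-$. The unitary $O_+^*O_-$ on $\ran P$ is therefore similar to a restriction of the positive operator $T^*T$. Its spectrum must be $\{1\}$, so it is the identity. Hence $T^*Tv=v$ for every $v\in\ran D^{1/4}P$.

By the three lines theorem $\norm{T_w}\le1$ for $|\operatorname{Re}w|\le\frac14$. For $v$ as above, the holomorphic function $\ip{Tv}{T_wv}$ attains its maximum modulus $\norm{v}^2$ at $w=0$. It is constant, so $T_wv=Tv$, that is, $TD^{-w}v=D'^{-w}Tv$ for all $w$.

Let $\hat P$ and $\hat P'$ be the projections onto $\hat\fl$ and $\hat\fl'$. The vectors $D^{-w}v$ span $\ran\hat P$. It follows that $T\hat P=T_{1/4}\hat P$ is a real partial isometry from $\hat P$ onto $\hat P'$ which intertwines $D$ and $D'$. Lift it to a sequence of real contractions $O:\hat\fl\to\hat\fl'$.

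On $\hat\fl$ the operator $U'^*U$ agrees with $O$ and is isometric, up to negligible terms. Hence $\norm[2]{U-U'O}^2=o(n)$ there, and so $\norm[2]{\Lambda-\Lambda'O}^2=o(n)$. Composing with $D^{1/4}$ and using the intertwining gives the first half of \eqref{eq:relation}. The second half is symmetric.
\end{proof}

\subsection{Matching the atoms}\label{sec:matching}

Fix an orthonormal basis of $\ell_a$ for each type of atom.

\begin{lemma}\label{lem:moments}
Fix $r$, and for each atom $a$ of $\cH$ choose basis elements $X_{a,1},\dots,X_{a,r}$ of $\ell_a$. Then
\begin{equation}
\sum_a\big|\tau(X_{a,1}\cdots X_{a,r})-\tau'\big((OX_{a,1})\cdots(OX_{a,r})\big)\big|=o(n).
\end{equation}
The same holds for $O^*$ and the atoms of $\cH'$.
\end{lemma}
\begin{proof}
Write $Y_{a,l}=D'^{1/2}OX_{a,l}=Z+iZ'$ with Hermitian $Z,Z'\in\fm'$. These families satisfy the hypothesis of Lemma~\ref{lem:product}(ii). Their operator norms may be large, so we truncate them:
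\begin{equation}
Y_{a,l}^{(s)}=\frac{e^{isZ}-1}{is}+i\,\frac{e^{isZ'}-1}{is},\qquad\|Y^{(s)}_{a,l}\|\le4/s.
\end{equation}
For real $u$ we have $|e^{iu}-1-iu|^2\le C(u^2-2+2\cos u)$. Apply this to $u=sZ$ and $u=sZ'$ in the state $\xi\xi^*$. By Lemma~\ref{lem:product}, the sum over $a$ of the right hand sides may be evaluated in $\tau'$ instead, with error $o(n)$. Fourth moments in $\tau'$ are bounded, so
\begin{equation}
\sum_a\|(Y_{a,l}-Y_{a,l}^{(s)})\xi\|_2^2\le Cs^2n+o(n).
\end{equation}

Let $s_l=s^{2^{l-1}}$, so that $s_l=s\cdot s_1\cdots s_{l-1}$. Using \eqref{eq:relation}, move the factors $X_{a,l}$ across $\xi$ one at a time. This gives
\begin{equation}
\sum_a\|\xi X_{a,1}\cdots X_{a,r}-Y^{(s_1)}_{a,1}\cdots Y_{a,r}^{(s_r)}\xi\|_2\le Csn+o(n),
\end{equation}
with $C$ independent of $s$. Take inner products with $\xi$. By Lemma~\ref{lem:product} we may then replace $\xi^*\xi$ by $\tau$ and $\xi\xi^*$ by $\tau'$, with error $o(n)$.

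For Hermitian $Z_l\in\fm'$ of bounded $\norm[\tau']{\cdot}$-norm, the entire function $\tau'(e^{it_1Z_1}\cdots e^{it_rZ_r})$ is a product over the sites of factors $1+O(b_j^2)$, where $\sum_jb_j^2$ is bounded. It is therefore uniformly bounded on the unit polydisc, and its difference quotients at $0$ converge uniformly. So removing the truncations in the state $\tau'$ costs $O(s)$ per atom. Finally, $D'^{1/2}$ is multiplicative and preserves $\tau'$. Let $s\to0$.
\end{proof}

Let $P_a$ and $P_b'$ be the projections of $\hat\fl$ and $\hat\fl'$ onto the summands belonging to the atoms.

\begin{lemma}\label{lem:match}
There is a matching $a\mapsto b(a)$ that covers all but $o(n)$ atoms on each side, such that $\|O-\sum_aP'_{b(a)}OP_a\|_2^2=o(n)$.
\end{lemma}
\begin{proof}
Let $\kappa_r$ be the $r$th cumulant of $\tau$ on $\hat\fl$:
\begin{equation}
\kappa_r(X_1,\dots,X_r)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{I\in\pi}\tau\Big(\prod_{l\in I}X_l\Big),
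\end{equation}
where $\pi$ runs over the set partitions and products are taken in increasing order. It vanishes unless all arguments belong to one atom. Conversely, if all mixed cumulants of two subspaces vanish, then their moments factorise. The subspaces then commute, because $\tau$ is faithful, so they are independent.

\emph{The cumulants agree.} Let $O^\sharp\kappa'_r$ be the pullback of $\kappa'_r$. Since $\kappa_r$ is block diagonal, Lemma~\ref{lem:moments} gives $\ip{\kappa_r}{O^\sharp\kappa_r'}=\norm[2]{\kappa_r}^2+o(n)$. Applied to $O^*$, it shows that the same quantity is $\norm[2]{\kappa'_r}^2+o(n)$. As $O$ is a contraction, it follows that
\begin{equation}\label{eq:cumulants}
\|O^\sharp\kappa'_r-\kappa_r\|_2^2=o(n).
\end{equation}

\emph{A gap.} For a real symmetric $Q$ on $\hat\fl$, let $Q_l\kappa_r$ be $\kappa_r$ with $Q$ applied to its $l$th argument. We claim that there are $r_0$ and $c>0$, independent of $n$, such that
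\begin{equation}\label{eq:gap}
\sum_{r=2}^{r_0}\sum_{l=2}^r\norm[2]{Q_1\kappa_r-Q_l\kappa_r}^2\ge c\,\dist\big(Q,\spn\{P_a\}\big)^2,
\end{equation}
with distance in the Hilbert--Schmidt norm.

The components with all arguments in $\ell_a$ depend only on $P_aQP_a$. If they vanish for all $r$, then the eigenspaces of $P_aQP_a$ on $\ell_a$ are independent. As $\ell_a$ cannot be split, $P_aQP_a$ is then a multiple of $P_a$.

Next take $r\ge3$ and $l=2$, with the first argument $X$ in another atom and the remaining ones in $\ell_a$. These components are $\kappa_r(P_aQX,\cdot,\dots,\cdot)$. If they vanish for all $r\ge3$, then $P_aQX$ has no cumulants beyond the second, so it has a Gaussian distribution. It is bounded and has mean zero, so it is zero.

Both conditions are linear conditions on spaces of bounded dimension, and there are finitely many types of atoms. So finitely many $r$ suffice and there is a uniform gap in each block. Summing over the blocks proves \eqref{eq:gap}.

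\emph{The matching.} For any signs $\varepsilon_b$, the operator $Q'=\sum_b\varepsilon_bP'_b$ satisfies $Q'_1\kappa'_r=Q'_l\kappa'_r$. By \eqref{eq:cumulants} and $\norm[2]{OO^*-1}^2=o(n)$, the left hand side of \eqref{eq:gap} is $o(n)$ for $Q=O^*Q'O$, uniformly in the signs. Averaging over the signs gives
\begin{equation}
\sum_b\dist\big(O^*P'_bO,\spn\{P_a\}\big)^2=o(n).
\end{equation}
For all but $o(n)$ atoms $b$, the operator $O^*P'_bO$ is also within $o(1)$ of a projection of rank $\dim\ell_b$. Rounding the coefficients, it is within $o(1)$ of $\sum_{a\in I(b)}P_a$ for a nonempty set $I(b)$ of atoms. These sets are disjoint, since $\sum_bO^*P_b'O\le1$. The symmetric statement holds for $OP_aO^*$.

If $a\in I(b)$ and neither atom is exceptional, the two statements show that $\norm[2]{P'_bOP_a}^2$ is within $o(1)$ of both $\dim\ell_a$ and $\dim\ell_b$. So the dimensions agree and $I(b)=\{a\}$. These pairs cover all but $o(n)$ atoms, and they carry all but $o(n)$ of $\norm[2]{O}^2$.
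\end{proof}

\subsection{The local contraction}\label{sec:local}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemmas~\ref{lem:match} and~\ref{lem:tilt}(ii), the relation \eqref{eq:relation} remains true if $O$ is replaced by its blocks $O_a=P'_{b(a)}OP_a$. View $\xi$ as a unit vector in $\cH'\otimes\overline\cH$, and let $\omega_a$ be its marginal on a matched pair $(b,a)$, where $b=b(a)$. For all but $o(n)$ pairs, the following hold up to errors $o(1)$:
\begin{enumerate}[(a)]
\item the marginals of $\omega_a$ are $\tau'_b$ and $\bar\tau_a$;
\item $O_a$ is an orthogonal map of $\ell_a$ onto $\ell_b$;
\item $\omega_a$ is supported on operators $\zeta:H_a\to H_b$ with $\zeta X=(D'^{1/2}O_aX)\zeta$ for all $X\in\ell_a$.
\end{enumerate}
Suppose that these hold exactly. The operators $X$ generate $\mathcal{B}(H_a)$, and the operators $D'^{1/2}O_aX$ generate $\mathcal{B}(H_b)$. By Schur's lemma $\zeta$ is invertible and unique up to a scalar. So $\omega_a$ is pure, given by $\zeta_a=\tau_b'^{1/4}u_a\tau_a^{1/4}$ for a unitary $u_a$ with $u_a\tau_au_a^*=\tau'_b$. By compactness, for all but $o(n)$ pairs $\omega_a$ has fidelity $1-o(1)$ with a vector $\zeta_a$ of this form.

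Extend each $\zeta_a$ to an orthonormal basis of its pair, choose bases for the remaining atoms, and expand $\xi$ in the product basis. By Markov's inequality, half of its weight lies on basis vectors that differ from $\zeta_a$ on only $o(n)$ pairs. There are $e^{o(n)}$ such vectors, so one of them, $\zeta$, satisfies $|\ip{\zeta}{E'\xi_0E}|\ge e^{-o(n)}$.

Now expand $E=\sum_I\bigotimes_{i\in I}e_i$, and similarly $E'$. Let $\delta\to0$ bound the norms of the $e_i$ and $e_j'$. The terms with $|I|>\gamma n$ have total norm at most $\delta^{\gamma n/2}(1+\sqrt\delta)^{O(n)}$, so they can be discarded if $\gamma\to0$ slowly enough. There are $e^{o(n)}$ other terms, and one of them contributes at least $e^{-o(n)}$.

Move the $o(n)$ operators $e_i,e'_j$ of this term onto $\zeta$, and count the pairs they touch among the remaining atoms. The result is $\tau'^{1/4}M\tau^{1/4}$, where $M$ is a local contraction times a scalar of modulus at most $e^{o(n)}$. After rescaling we have a local contraction $M$ with
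\begin{equation}
|\ip{N}{R'MR}_*|=|\ip{G}{M}_*|\ge e^{-o(n)}.
\end{equation}
The eigenprojections $R$ and $R'$ are time averages of unimodular multiples of $\tau^{is}$ and $\tau'^{is'}$. Hence $|\ip{N}{\tau'^{is'}M\tau^{is}}_*|\ge e^{-o(n)}$ for some real $s,s'$. The contraction $\tau'^{is'}M\tau^{is}$ is still local, because $\tau$ and $\tau'$ are products over the atoms.
\end{proof}

\subsection{Proof of the theorems}\label{sec:end}

\begin{proposition}\label{prop:final}
Let $x$ and $y$ be as in Theorem~\ref{thm:main}. If they are in contact, then they coincide.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:local} to each party in turn. The unitaries $u_a$ identify the atoms of $\Psi$ with those of $\Phi$, with $o(n)$ exceptions. For a site $i$ of $\Psi$ without exceptional atoms, let $F_i$ be the fidelity of its state with the marginal of $\Phi$ on the corresponding atoms.

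Every site has boundedly many atoms. So these sites can be divided into boundedly many classes such that no site of $\Phi$ meets two sites of the same class. For a class $I$, insert into \eqref{eq:contact} the projection onto the states of the sites in $I$. This bounds the squared overlap by $\prod_{i\in I}F_i$. Hence $\sum_i(1-F_i)=o(n)$, and the same holds for the sites of $\Phi$.

The marginal of a prime on a nonempty proper subset of its atoms is mixed, since otherwise the prime would factorise. There are finitely many such marginals, so their largest eigenvalues are at most $1-c$ for some $c>0$. If the site $i$ contains some but not all atoms of a site of $\Phi$, then $F_i\le1-c$. So all but $o(n)$ sites of $\Psi$ are unions of sites of $\Phi$, and conversely. All but $o(n)$ sites are therefore matched one to one.

For a matched pair of sites, $F_i$ is the squared overlap of the two primes under a local unitary. By compactness it is bounded away from $1$ unless they are LU-equivalent. Thus each LU class occurs equally often in $\Psi$ and in $\Phi$, up to $o(n)$.
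\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
If there is no such $c$, then the hypothesis of Proposition~\ref{prop:overlap} holds along an infinite set of $n$. So $x$ and $y$ are in contact, contradicting Proposition~\ref{prop:final}. Contact is a symmetric relation, so the same argument applies with $x$ and $y$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combinations that coincide are related by local unitaries. Conversely, marginal entropies do not increase under asymptotic LOCC with sublinear auxiliary entanglement \cite[Lemma 1 and Theorem 2]{BPRST}. So if $x$ and $y$ are convertible to each other, then $S_A(x)=S_A(y)$ for every party $A$. LOCC channels are separable, and Theorem~\ref{thm:decay} shows that $x$ and $y$ coincide.
\end{proof}

\end{document}
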